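\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\YES}{\mathcal{YES}}
\newcommand{\NO}{\mathcal{NO}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\corr}{\mathsf{corr}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\miss}{\mathsf{miss}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Tolerant Junta Testing with $2^{k^{o(1)}}$ Queries\\ and Arbitrarily Small Slack}
\author{Claude}
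\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many queries are needed to decide whether a Boolean function is close to a function of few variables. Our main result is that for all fixed $\eps,\eta>0$, an adaptive algorithm with $2^{k^{o(1)}}$ queries, independent of the number of variables, distinguishes functions that are $\eps_1$-close to a $k$-junta from functions that are $(\eps_1+\eps)$-far from every $(1+\eta)k$-junta. The best previous bound for this problem was $2^{\tilde O(k^{1/3})}$. It follows that with $2^{k^{o(1)}}$ queries one can estimate the distance of any function to $j$-juntas, with no slack at all, for almost every $j\in[k,2k]$. Non-adaptive algorithms need $2^{\Omega(\sqrt k)}$ queries even with slack.

The algorithm rests on a theorem about set disjointness. Under every product distribution on subsets of an $N$-element universe, if one player may first delete a small fraction of the universe from his set, then disjointness can be decided with $N^{o(1)}$ bits of communication.
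\end{abstract}

\section{Introduction}

A function $f:\{\pm1\}^n\to\{\pm1\}$ is a \emph{$k$-junta} if it depends on at most $k$ of its variables. The problem of testing this property was posed by Fischer et al.~\cite{FKRSS}. For a constant distance parameter its query complexity is $\Theta(k\log k)$ \cite{Blais,Saglam}. Chen, Liu, Servedio, Sheng and Xie \cite{CLSSX} showed that $\poly(k)$ queries still suffice when distance is measured under an unknown distribution, and that adaptivity is then indispensable. Bshouty \cite{Bshouty} made their upper bound nearly linear.

These testers search for evidence of $k+1$ relevant variables, so they rely on the function being \emph{exactly} a junta in the yes-case. A little noise can make every variable relevant. Coping with noise, even under the uniform distribution, is the main open problem in junta testing.

\medskip\noindent{\bf Tolerant testing.}
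The model is due to Parnas, Ron and Rubinfeld \cite{PRR}. Let $\dist_k(f)$ be the least fraction of inputs on which $f$ disagrees with a $k$-junta. A \emph{$(k,k',\eps_1,\eps_2)$-tester} makes black-box queries to $f$. With probability at least $2/3$ it must accept if $\dist_k(f)\le\eps_1$ and reject if $\dist_{k'}(f)\ge\eps_2$. We call $\eps=\eps_2-\eps_1$ the \emph{gap} and $k'-k$ the \emph{slack}.

\medskip\noindent{\bf Prior results on tolerant junta testing.}
Without slack and for a constant gap, De, Mossel and Neeman \cite{DMN} gave a tester with $2^k\poly(k)$ queries. Iyer, Tal and Whitmeyer \cite{ITW} improved this to $2^{\tilde O(\sqrt k)}$. Nadimpalli and Patel \cite{NP} achieved that bound non-adaptively, matching a lower bound of \cite{CDLNS}. The best adaptive bound is $2^{\tilde O(k^{1/3})}$, due to Chen, Patel and Servedio \cite{CPS}. The known adaptive lower bounds have the form $k^{\Omega(\log(1/\eps))}$ \cite{CP,TY}.

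Polynomially many queries suffice if the slack is large. Blais et al.~\cite{BCELR} handle $k'=O(k)$ when $\eps_2/\eps_1$ is a large constant. For a general gap, \cite{DMN} handle $k'=O(k^2/\eps^2)$ and \cite{ITW} handle $k'=O(k/\eps^2)$. For a small gap and $k'=1.01k$, or even $k'=2k$, we know of no published bound better than the one without slack.

\subsection{Our results}

We show that an arbitrarily small relative slack brings the exponent of $k$ down from $1/3$ to $o(1)$.

\begin{theorem}[Upper bound]\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $k,m\ge1$ be integers, $0\le\eps_1<\eps_2\le1/2$, $\eps=\eps_2-\eps_1$ and $0<\eta\le1$. Then there is an adaptive $(k,(1+\eta)k,\eps_1,\eps_2)$-tester whose query complexity is at most
\[
\exp\Big(k^{3/m}\cdot\big(2/(\eps\eta)\big)^{(Cm)^m}\Big).
\]
\end{theorem}

For fixed $\eps$ and $\eta$, take the largest $m$ with $(Cm)^m\le\sqrt{\log k}$. The bound becomes
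\[
\exp\big(k^{O(\log\log\log k/\log\log k)}\big)=2^{k^{o(1)}}.
\]
Taking $m$ constant shows that for every $\gamma>0$ there is a $\gamma'>0$ such that $2^{O(k^\gamma)}$ queries suffice for gap $k^{-\gamma'}$ and slack $k^{1-\gamma'}$.

The slack matters only at those $k$ where $\dist_k(f)$ drops sharply, and a bounded monotone sequence has few sharp drops. This gives two statements in which no slack appears.

\begin{corollary}\label{cor:profile}
Fix $\eps,\zeta\in(0,1)$. With $2^{k^{o(1)}}$ queries to $f$ and with probability at least $2/3$, one can
\begin{enumerate}
\item[(i)] output numbers $d_k,\dots,d_{2k}$ such that $|d_j-\dist_j(f)|\le\eps$ for all but $\zeta k$ values of $j$;
\item[(ii)] estimate the size-penalized distance $\min_{j\ge0}\big(\dist_j(f)+j/k\big)$ to within $\pm\eps$.
\end{enumerate}
\end{corollary}

As in the distribution-free problem of \cite{CLSSX}, adaptivity is essential.

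\begin{theorem}[Lower bound]\label{thm:lower}
Every non-adaptive $(k,1.01k,0.01,0.4)$-tester for functions of $n=2k$ variables makes $2^{\Omega(\sqrt k)}$ queries.
\end{theorem}

The construction behind Theorem~\ref{thm:lower} follows \cite{PRW,CDLNS}; we only verify that it withstands slack.

Our results do not settle the case $\eta=0$ for every $k$. Whether it can be solved with $2^{k^{o(1)}}$ queries remains open. Our bounds concern queries only, and the tester is not computationally efficient.

\subsection{Ideas and techniques}

\noindent{\bf The algorithm.}
Let $J$ be a set of variables and $Y$ its complement. The best junta on $J$ is the sign of the function that keeps exactly those Fourier coefficients $\hat f(S)$ with $S\cap Y=\emptyset$. Evaluating one set $J$ is cheap. The difficulty is to evaluate exponentially many sets with the same queries. As in \cite{CPS}, this leads to the problem of approximating the predicate ``$S\cap Y=\emptyset$''.

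Our tester keeps a pool of candidate sets. In each round it uses a short protocol that looks for an element of $S\cap Y$ and never reports one falsely. Such a protocol yields an upper bound on the quality of every candidate at once, and candidates with a low bound are discarded. The bound needs to be tight only for a typical $Y$ in the pool and a typical $S$ in the spectrum of $f$. These two sets are independent, so only product distributions matter.

Disjointness is hard even for product distributions \cite{BFS}. Our main technical result, Theorem~\ref{thm:thin}, says that it becomes easy after a few elements are deleted from $Y$. The deleted elements depend on $Y$ but not on $S$. Deleting them from $Y$ means adding them to the junta, which is where the slack is spent.

\medskip\noindent{\bf Thinning.}
Fix $Y$ and consider the sets $S$ whose intersection with $Y$ the current protocol fails to notice. By the duality between matchings and covers, either a few elements of $Y$ account for almost all these failures, or the failures can be matched to elements of $Y$ without overloading any element. In the first case we delete those few elements. In the second case we show how to improve the protocol.

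The obvious attempt is to sample a likely element of $S$ and ask whether it is in $Y$. This can fail badly, for instance on the Ruzsa--Szemer\'edi graphs of \cite{FLNRRS}. We therefore first reveal some coordinates of $Y$ to make the others nearly uncorrelated on average, as in correlation rounding \cite{BRS,RT}. If the obvious attempt still fails, then a certain graph on the universe has many large eigenvalues. By the argument of Arora, Barak and Steurer \cite{ABS}, much of this graph is then covered by small sets that retain a noticeable share of their edges. One sampled element of $S$ selects such a set, and we recurse inside it. Each step shrinks the universe by a factor $N^{1/m}$, so there are at most $m$ steps.

\medskip\noindent{\bf Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:warmup} turns protocols into estimates of correlation. Section~\ref{sec:main} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:profile} from the thinning theorem, which is proved in Section~\ref{sec:thin}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

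\section{Preliminaries}\label{sec:prelim}

\noindent{\bf Notation.}
Logarithms are binary, and $\overline J$ is the complement of $J$. Norms of functions on the cube are taken under the uniform distribution, and norms of vectors are unnormalized. For $f:\{\pm1\}^n\to[-1,1]$ and $Y\subseteq[n]$, let
\[
A_Yf=\sum_{S\cap Y=\emptyset}\hat f(S)\chi_S
\]
be the result of averaging $f$ over the variables in $Y$. The operator $A_Y$ does not increase $L_1$ norms. Put
\[
\corr(f,J)=\|A_{\overline J}f\|_1,\qquad \corr_k(f)=\max_{|J|\le k}\corr(f,J).
\]
Then $\corr(f,J)$ is the largest correlation of $f$ with a Boolean function of the variables in $J$, and it is monotone in $J$. For Boolean $f$ we have $\corr_k(f)=1-2\dist_k(f)$. An \emph{unbiased oracle} for a $[-1,1]$-valued function $F$ returns, on input $z$, an independent random sign with expectation $F(z)$.

\medskip\noindent{\bf Reducing the number of variables.}
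We use the coordinate oracles of \cite{DMN}; see also \cite{ITW}.

\begin{theorem}[\cite{DMN}]\label{thm:dmn}
Given $k$, $\tau>0$ and query access to a Boolean function $f$, one can with $\poly(k/\tau)$ queries and with probability at least $0.99$ construct procedures $h_1,\dots,h_\ell$, where $\ell\le\poly(k/\tau)$, with the following properties. There are distinct coordinates $i_1,\dots,i_\ell$ and signs $\sigma_1,\dots,\sigma_\ell$, unknown to the algorithm, such that
\begin{enumerate}
\item[(i)] on any input $x$, the procedure $h_j$ returns $\sigma_jx_{i_j}$ with error probability at most $\zeta$, using $\poly(k/\tau,\log(1/\zeta))$ queries;
\item[(ii)] some $J\subseteq\{i_1,\dots,i_\ell\}$ with $|J|\le k$ has $\corr(f,J)\ge\corr_k(f)-\tau$.
\end{enumerate}
\end{theorem}

Define $F:\{\pm1\}^\ell\to[-1,1]$ by $F(z)=\E[f(x)\mid \sigma_jx_{i_j}=z_j\text{ for all }j]$. Then
\begin{equation}\label{eq:reduce}
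\corr_k(F)\ge\corr_k(f)-\tau,\qquad \corr_{k'}(F)\le\corr_{k'}(f)\quad\text{for every }k'.
\end{equation}
As in \cite{DMN,ITW}, an unbiased oracle for $F$ can be simulated. Start from a uniform $x$. For each $j$ with $h_j(x)\ne z_j$, draw random sets containing each coordinate with probability $1/\ell$, until one is found whose flipping changes $h_j$ and no other $h_{j'}$, and flip it. Each trial succeeds with probability at least $1/(e\ell)$. The coordinates other than $i_1,\dots,i_\ell$ remain uniform, so we may return $f(x)$. Hence $q$ oracle calls can be simulated with $q\cdot\poly(k/\tau,\log q)$ queries and total failure probability at most $0.01$.

\medskip\noindent{\bf Detectors.}
Our protocols have the following restricted form.

\begin{definition}
A \emph{detector} over a finite set $V$ is a binary decision tree $T$ whose input is a pair $(S,Y)$ of subsets of $V$. Each internal node asks either ``is $u\in Y$?'' for some $u\in V$, or ``is $S\cap Z=\emptyset$?'' for some $Z\subseteq V$. The output $T(S,Y)$ is $0$ or $1$, and it may be $1$ only if $S\cap Y\neq\emptyset$. We say that $T$ \emph{misses} $(S,Y)$ if $S\cap Y\ne\emptyset$ and $T(S,Y)=0$. A \emph{randomized detector} is a distribution over detectors, and its depth is the largest depth in its support.
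\end{definition}

Given an ordered list of elements of $V$, a detector can find the first one that lies in $S$, or learn that there is none, by binary search with $\lceil\log(|V|+1)\rceil$ questions.

\section{Warmup: From detectors to correlation estimates}\label{sec:warmup}

Let $F:\{\pm1\}^\ell\to[-1,1]$ and let $T$ be a detector over $[\ell]$. For $J\subseteq[\ell]$ define
\[
F_{T,J}=\sum_{S:\,T(S,\overline J)=0}\hat F(S)\chi_S,
\qquad
\miss_T(J)=\sum_{S:\,T\text{ misses }(S,\overline J)}\hat F(S)^2 .
\]

\begin{lemma}\label{lem:estimate}
(i) For every $J$,
\[
\corr(F,J)\le\|F_{T,J}\|_1\le\corr(F,J)+\sqrt{\miss_T(J)}.
\]
(ii) If $T$ has depth $L$, then with $2^{O(L)}\poly(\ell,1/\eps,\log(1/\zeta))$ calls to an unbiased oracle for $F$ one can, with probability at least $1-\zeta$, estimate $\|F_{T,J}\|_1$ to within $\pm\eps/4$ for all $J\subseteq[\ell]$ simultaneously.
\end{lemma}

\begin{proof}
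If $S\subseteq J$ then $T(S,\overline J)=0$. Thus $A_{\overline J}F_{T,J}=A_{\overline J}F$, which gives the first inequality. By Parseval, $\|F_{T,J}-A_{\overline J}F\|_2^2=\miss_T(J)$, which gives the second.

For (ii), let $D_Z(S)=\one[S\cap Z=\emptyset]$, so that $D_ZD_{Z'}=D_{Z\cup Z'}$. The indicator that $(S,\overline J)$ reaches a given leaf is a $\{0,1\}$-valued function of $J$ times at most $L$ factors of the form $D_Z(S)$ or $1-D_Z(S)$. Expand these products and sum over the leaves labeled $0$. We obtain a family $\mathcal Z$ of at most $4^L$ sets, not depending on $J$, and known coefficients $c_Z(J)$ such that
\[
F_{T,J}=\sum_{Z\in\mathcal Z}c_Z(J)\,A_ZF,\qquad \sum_{Z\in\mathcal Z}|c_Z(J)|\le4^L .
\]
In particular $|F_{T,J}|\le4^L$. Draw $O(16^L(\ell+\log(2/\zeta))/\eps^2)$ uniform points. By Hoeffding's inequality and a union bound, with probability at least $1-\zeta/2$ the average of $|F_{T,J}|$ over these points is within $\eps/8$ of $\|F_{T,J}\|_1$ for all $J$. For each sampled point $z$ and each $Z\in\mathcal Z$, estimate $A_ZF(z)$ to within $4^{-L}\eps/8$ by repeatedly resampling the coordinates in $Z$, with total failure probability at most $\zeta/2$. This gives every $F_{T,J}(z)$ to within $\eps/8$.
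\end{proof}

The lower bound in part (i) holds for every $J$, however badly the detector performs on it. So the tester never has to find out which of its estimates are tight.

\section{Proof of Theorem~\ref{thm:main}: A tester with $2^{k^{o(1)}}$ queries}\label{sec:main}

From now on $m\ge1$ is a fixed integer and $\Gamma=200m$.

\subsection{The thinning theorem}

\begin{theorem}[Thinning]\label{thm:thin}
Let $K\ge2$ be an integer, $|V|\le K^m$ and $0<\delta\le1$. Let $\bS$ and $\bY$ be independent random subsets of $V$ with arbitrary distributions. Then there are a map $Y\mapsto Y^*\subseteq Y$ and a detector $T$ of depth at most $K^3(2/\delta)^{4\Gamma^m}$ such that
\[
\E\,|\bY\setminus\bY^*|\le\delta|V|
\qquad\text{and}\qquad
\Pr\big[T\text{ misses }(\bS,\bY^*)\big]\le\delta .
\]
\end{theorem}

The theorem cannot be applied directly, for two reasons. The tester does not know the spectrum of $F$, and the slack $\eta k$ may be tiny compared with $\ell$. The next lemma removes both obstacles. Set
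\[
\xi=\frac{\eps^2}{8},\quad \delta=\frac{\eta\xi^2}{9},\quad K=\big\lceil(3k/\xi)^{1/m}\big\rceil,\quad
L=\lceil\log(\ell+1)\rceil+1+K^3(2/\delta)^{4\Gamma^m}.
\]
A \emph{strategy} consists of a detector $T$ over $[\ell]$ of depth at most $L$, and a map that sends each $J\subseteq[\ell]$ with $|J|\le k$ to a set $J^+\supseteq J$ with $|J^+|\le(1+\eta)k$.

\begin{lemma}\label{lem:universal}
For every distribution $\nu$ on subsets of $[\ell]$ of size at most $k$, there is a distribution $\Pi_\nu$ on strategies such that for every $S\subseteq[\ell]$,
\[
\Pr\big[T\text{ misses }(S,\overline{\bJ^+})\big]\le\xi ,
\]
where the strategy is drawn from $\Pi_\nu$ and, independently, $\bJ\leftarrow\nu$.
\end{lemma}

\subsection{Description of the main algorithm and the proof of correctness}

The algorithm is given in Figure~\ref{fig:sieve}. There are finitely many strategies, so $\Pi_\nu$ can be found by linear programming, without any queries.

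\begin{figure}[ht]
\fbox{\begin{minipage}{0.96\linewidth}
{\bf Algorithm JuntaSieve}$(f,k,\eta,\eps_1,\eps_2)$\\
{\bf Input:} Query access to $f:\{\pm1\}^n\to\{\pm1\}$.\quad {\bf Output:} ``accept'' or ``reject.''
\begin{enumerate}
\item Apply Theorem~\ref{thm:dmn} with $\tau=\eps$ to obtain an unbiased oracle for $F:\{\pm1\}^\ell\to[-1,1]$.
\item Set $\alpha=1-2\eps_1-\eps$, $R=\lceil k\log(\ell+1)\rceil+7$ and $\calC=\{J\subseteq[\ell]:|J|\le k\}$.
\item Repeat $R$ times:
\begin{enumerate}
\item Let $\nu$ be uniform on $\calC$. Draw a strategy $(T,\,J\mapsto J^+)$ from $\Pi_\nu$.
\item Use Lemma~\ref{lem:estimate} with $\zeta=1/(100R)$ to estimate $\|F_{T,J^+}\|_1$ for all $J\in\calC$.
\item Remove from $\calC$ every $J$ whose estimate is less than $\alpha-\eps/4$.
\item If $\calC=\emptyset$, reject.
\end{enumerate}
\item Accept.
\end{enumerate}
\end{minipage}}
\caption{The tolerant tester.}\label{fig:sieve}
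\end{figure}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:universal}]
Since $\ell\le\poly(k/\eps)$, we have $L\le k^{3/m}(2/(\eps\eta))^{O(\Gamma^m)}$. The algorithm makes $2^{O(L)}\poly(k/\eps)$ queries, which is within the stated bound.

Step 1 and the simulation of the oracle fail with probability at most $0.02$, so we analyze the algorithm with a true unbiased oracle for a function $F$ satisfying \eqref{eq:reduce}. Call a round \emph{accurate} if all its estimates are within $\eps/4$. With probability at least $0.99$ every round is accurate.

Suppose $\dist_k(f)\le\eps_1$. By \eqref{eq:reduce}, some $J$ with $|J|\le k$ has $\corr(F,J)\ge\alpha$. In every round,
\[
\|F_{T,J^+}\|_1\ge\corr(F,J^+)\ge\corr(F,J)\ge\alpha .
\]
So no accurate round removes $J$, and the algorithm accepts.

Suppose $\dist_{(1+\eta)k}(f)\ge\eps_2$. By \eqref{eq:reduce}, every set $J^+$ has $\corr(F,J^+)\le\alpha-\eps$. If $J$ survives an accurate round then $\|F_{T,J^+}\|_1\ge\alpha-\eps/2$, so $\miss_T(J^+)\ge\eps^2/4$ by Lemma~\ref{lem:estimate}. Since $\sum_S\hat F(S)^2\le1$, Lemma~\ref{lem:universal} gives $\E[\miss_T(\bJ^+)]\le\eps^2/8$ for a uniform $\bJ\in\calC$. By Markov's inequality, the expected fraction of $\calC$ with $\miss_T(J^+)\ge\eps^2/4$ is at most $1/2$.

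Let $X_t$ be the size of $\calC$ after $t$ rounds if these rounds were all accurate, and let $X_t=0$ otherwise. We have shown that $\E X_{t+1}\le\E X_t/2$. Since $X_0\le(\ell+1)^k$, we get $\Pr[X_R>0]\le2^{-7}$. So the algorithm rejects with probability more than $2/3$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:universal}}

By the minimax theorem it suffices to find, for each distribution of a random set $\bS$ independent of $\bJ$, a single strategy that misses $(\bS,\overline{\bJ^+})$ with probability at most $\xi$.

Let $V=\{i:\Pr[i\in\bJ]\ge\xi/3\}$, so that $|V|\le3k/\xi\le K^m$. Apply Theorem~\ref{thm:thin} to $\bS\cap V$ and $\bY=V\setminus\bJ$, obtaining a map $Y\mapsto Y^*$ and a detector $T_0$. For $Y=V\setminus J$, set $J^+=J\cup(Y\setminus Y^*)$ if $|Y\setminus Y^*|\le\eta k$, and $J^+=J$ otherwise. Since $\E|\bY\setminus\bY^*|\le\delta|V|\le\eta k\xi/3$, the second case has probability at most $\xi/3$.

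The detector $T$ first searches for the least element $i$ of $S\setminus V$. If there is one, it outputs $1$ exactly when $i\in\overline{J^+}$. Otherwise it runs $T_0$. Its depth is at most $L$. A miss requires one of three events:
\begin{itemize}
\item the element $i$ exists and lies in $\bJ$;
\item $|\bY\setminus\bY^*|>\eta k$;
\item $T_0$ misses $(\bS\cap V,\bY^*)$.
\end{itemize}
Each has probability at most $\xi/3$. \qed

\subsection{Proof of Corollary~\ref{cor:profile}}

Let $\eta=\eps\zeta/2$. For each $1\le j\le2k$, run the tester for $j$-juntas with gap $\eps/4$ for every multiple $\eps_1$ of $\eps/4$ in $[0,1/2-\eps/4]$. Amplify so that all runs are correct with probability at least $0.9$. Let $d_j$ be the least accepted value of $\eps_1$, or $1/2$ if there is none. Then
\begin{equation}\label{eq:sandwich}
\dist_{(1+\eta)j}(f)-\eps/2\le d_j\le\dist_j(f)+\eps/2 .
\end{equation}
An estimate of $\E f$ gives a number $d_0$ that satisfies \eqref{eq:sandwich} too.

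For (i), let $w=\lfloor2\eta k\rfloor$. The nonnegative numbers $\dist_j(f)-\dist_{j+w}(f)$, for $k\le j\le2k$, sum to at most $w/2$ by telescoping. So at most $w/\eps\le\zeta k$ of them exceed $\eps/2$. For every other $j$, \eqref{eq:sandwich} gives $|d_j-\dist_j(f)|\le\eps$.

For (ii), the minimum is attained at some $j\le k$, because $\dist_0(f)\le1/2$. By \eqref{eq:sandwich}, $\min_{j\le k}(d_j+j/k)$ exceeds it by at most $\eps/2$ and falls short of it by at most $\eps/2+\eta\le\eps$. \qed

\section{Proof of Theorem~\ref{thm:thin}: Disjointness after thinning}\label{sec:thin}

Fix $K\ge2$ and a nonempty set $V$ with $|V|\le K^m$.

\subsection{Reduction to a search lemma}

A \emph{weighting} assigns to each $Y\subseteq V$ numbers $a_u(Y)\ge0$, $u\in V$, that vanish for $u\notin Y$. It defines a way of selecting an element of $S\cap Y$:
\[
q_Y(u\mid S)=\frac{a_u(Y)\,\one[u\in S]}{1+\sum_{v\in S}a_v(Y)} .
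\]
These numbers vanish unless $u\in S\cap Y$, and their sum over $u$ is at most $1$.

\begin{definition}
Fix a weighting. An \emph{instance} $(B,\mu,\nu,P)$ consists of a nonempty set $B\subseteq V$, a measure $\mu$ on subsets of $V$ of total mass at most $1$, a distribution $\nu$ on subsets of $V$, and numbers $P(S,Y,u)\ge0$ for $S,Y\subseteq V$ and $u\in B$, such that
\begin{enumerate}
\item[{\bf(A)}] $P(S,Y,u)\le\mu(S)\,\nu(Y)\,q_Y(u\mid S)$ for all $S,Y,u$;
\item[{\bf(B)}] $\sum_SP(S,Y,u)\le\nu(Y)/|B|$ for all $Y,u$.
\end{enumerate}
Its \emph{mass} is $\sum_{S,Y,u}P(S,Y,u)$, which is at most $1$. The \emph{value} of a randomized detector $T$ on the instance is $\sum_{S,Y,u}P(S,Y,u)\Pr[T(S,Y)=1]$.
\end{definition}

For each $Y$, one should view $P$ as a fractional matching of sets $S$ to elements of $S\cap Y$. Condition (B) says that no element is overloaded. The following lemma is the heart of the paper.

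\begin{lemma}[Search]\label{lem:search}
Let $0\le j\le m$ and $0<c\le1/2$. For every instance with $|B|\le K^j$ and mass at least $c$, there is a randomized detector of depth at most $K^3c^{-\Gamma^j}$ and value at least $c^{\Gamma^j}$.
\end{lemma}

We first show how it implies Theorem~\ref{thm:thin}. The weights in the next lemma are those of proportional allocation (compare \cite{AZM}).

\begin{lemma}\label{lem:step}
Let $\bS,\bY$ be independent random subsets of $V$ and let $0<c\le1/2$. There are a detector $T$ of depth at most $K^3c^{-2\Gamma^m}$ and a map $Y\mapsto Y'\subseteq Y$ such that
\[
\E\,|\bY\setminus\bY'|\le c|V|
\qquad\text{and}\qquad
\Pr\big[T(\bS,\bY)=0\text{ and }\bS\cap\bY'\ne\emptyset\big]\le2c .
\]
\end{lemma}

\begin{proof}
Let $\mu$ and $\nu$ be the distributions of $\bS$ and $\bY$. Start with the detector $T$ that always outputs $0$, and repeat the following step.

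Put $\mu_Y(S)=\mu(S)\one[T(S,Y)=0]$. For each $Y$, maximize
\[
\Psi(b)=\frac1{|V|}\sum_{u\in Y}b_u-\sum_S\mu_Y(S)\ln\Big(1+\sum_{u\in S\cap Y}e^{b_u}\Big)
\]
over $b\in(-\infty,0]^Y$. The maximum is attained, since $\Psi$ is continuous and $\Psi(b)\le\sum_ub_u/|V|$. At a maximizer, set $a_u(Y)=e^{b_u}$ for $u\in Y$. We have
\[
\frac{\partial\Psi}{\partial b_u}=\frac1{|V|}-\lambda_u(Y),
\qquad\text{where}\quad \lambda_u(Y)=\sum_S\mu_Y(S)\,q_Y(u\mid S).
\]
So $\lambda_u(Y)\le1/|V|$ for all $u\in Y$, with equality whenever $a_u(Y)<1$. Hence
\[
P(S,Y,u)=\nu(Y)\,\mu_Y(S)\,q_Y(u\mid S)
\]
defines an instance $(V,\mu,\nu,P)$.

Suppose its mass is at least $c$. Apply Lemma~\ref{lem:search} with $j=m$ and fix the randomness. This gives a detector $T'$ of depth at most $K^3c^{-\Gamma^m}$ and value at least $c^{\Gamma^m}$. Since $\sum_uP(S,Y,u)\le\nu(Y)\mu_Y(S)$, the probability that $T$ outputs $0$ and $T'$ outputs $1$ is at least $c^{\Gamma^m}$. Replace $T$ by the detector that runs $T$ and $T'$ and outputs their OR. This can happen at most $c^{-\Gamma^m}$ times, which gives the depth bound.

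Eventually the mass is less than $c$. We then stop and set $Y'=\{u\in Y:a_u(Y)=1\}$. Every $u\in Y\setminus Y'$ has $\lambda_u(Y)=1/|V|$, so $\E|\bY\setminus\bY'|$ is at most $|V|$ times the mass. If $S\cap Y'\ne\emptyset$ then $\sum_uq_Y(u\mid S)\ge1/2$. So the probability in the statement is at most twice the mass.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin} assuming Lemma~\ref{lem:search}]
Let $r=\lceil2/\delta\rceil\le3/\delta$ and $c=\delta^2/4$. Put $\bY_0=\bY$. For $0\le i<r$, apply Lemma~\ref{lem:step} to $\bS$ and $\bY_i$, obtaining a detector $T_i$ and a set $\bY_{i+1}\subseteq\bY_i$ that is a function of $\bY_i$.

The numbers $p_i=\Pr[\bS\cap\bY_i\ne\emptyset]$ are non-increasing, so $p_i-p_{i+1}\le1/r$ for some $i<r$. Take $\bY^*=\bY_i$ and $T=T_i$. Then $\E|\bY\setminus\bY^*|\le rc|V|\le\delta|V|$. If $T$ misses $(\bS,\bY_i)$, then either $T$ outputs $0$ although $\bS$ meets $\bY_{i+1}$, or $\bS$ meets $\bY_i$ but not $\bY_{i+1}$. This has probability at most $2c+1/r\le\delta$. The depth is at most $K^3c^{-2\Gamma^m}=K^3(2/\delta)^{4\Gamma^m}$.
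\end{proof}

\subsection{Two tools}

Both tools are known, and we prove them in the form we need. The first is correlation rounding \cite{BRS,RT}.

\begin{lemma}\label{lem:pin}
Let $\by\in\{0,1\}^B$ be a random vector and let $t\ge1$ be an integer. There is a set $R\subseteq B$ with $|R|<t$ such that
\[
\E_{\by_R}\Big[\frac1{|B|^2}\sum_{u,v\in B}\Cov(\by_u,\by_v\mid\by_R)^2\Big]\le\frac1{16t}.
\]
\end{lemma}

\begin{proof}
Let $\Phi(R)=|B|^{-1}\sum_u\E\Var(\by_u\mid\by_R)\in[0,1/4]$. Conditioning on a non-constant bit $\by_v$ lowers the expected variance of $\by_u$ by $\Cov(\by_u,\by_v)^2/\Var(\by_v)\ge4\Cov(\by_u,\by_v)^2$. So if $R$ violates the inequality, then adding some element to $R$ lowers $\Phi$ by more than $1/(4t)$. Starting from $R=\emptyset$, this cannot happen $t$ times.
\end{proof}

The second is the theorem of Arora, Barak and Steurer \cite{ABS}, in the regime of small eigenvalues \cite{Steurer}.

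\begin{lemma}\label{lem:abs}
Let $N\le K^m$ and $0<\lambda<1$. Let $Q$ be a symmetric positive semidefinite matrix of order at most $N$, with nonnegative entries and row sums at most $1$. Call a set $C$ of indices a \emph{pocket} if
\[
0<|C|\le N/K\qquad\text{and}\qquad \one_C^{\top}Q\one_C\ge\frac{\lambda^{2m}}8\,|C| .
\]
If there is no pocket, then $Q$ has at most $4K^3\lambda^{-m-2}$ eigenvalues larger than $\lambda$.
\end{lemma}

\begin{proof}
Suppose it has more. Choose an integer $s\ge1$ with $\lambda/K\le\lambda^s\le1/K$, and put $\theta=\lambda^m$ and $\tau=K/N$. Then $\tr Q^{2s}\ge4K/\theta$, so some basis vector $e$ has $\|Q^se\|_2^2\ge4\tau/\theta$. This exceeds $1/N\ge\theta^s$. Hence for some $0\le i<s$ the vector $h=Q^ie$ satisfies $\|Qh\|_2^2\ge\theta\|h\|_2^2$. Since $0\preceq Q\preceq I$, we have
\[
h\ge0,\qquad\|h\|_1\le1,\qquad\|h\|_2^2\ge4\tau/\theta,\qquad h^\top Qh\ge\theta\|h\|_2^2 .
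\]
Let $g_u=\max(h_u-\tau,0)$. The support of $g$ has size at most $1/\tau=N/K$. From $h\le g+\tau\one$ we get
\[
h^\top Qh\le g^\top Qh+\tau\le g^\top Qg+2\tau .
\]
Therefore $g^\top Qg\ge(\theta/2)\|h\|_2^2\ge(\theta/2)\|g\|_2^2$, and $g\ne0$.

Consider the level sets $C_x=\{u:g_u^2>x\}$ for $x>0$. We have $\int_0^\infty|C_x|\,dx=\|g\|_2^2$, and by Cauchy--Schwarz,
\[
\int_0^\infty\one_{C_x}^\top Q\one_{C_x}\,dx=\sum_{u,v}Q_{uv}\min(g_u^2,g_v^2)
\ge\frac{(g^\top Qg)^2}{\sum_{u,v}Q_{uv}\max(g_u^2,g_v^2)}\ge\frac{\theta^2}8\|g\|_2^2 .
\]
So some nonempty $C_x$ is a pocket, a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:search}}

We use induction on $j$, for all $c$ at once. If $j=0$ then $B=\{u\}$. The detector that checks whether $u\in S$ and $u\in Y$ has depth $2$, and its value equals the mass.

Let $j\ge1$. Write $N=|B|$, identify $Y\cap B$ with its indicator vector $y\in\{0,1\}^B$, and set
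\[
\lambda=c^{30},\qquad\kappa=\frac{\lambda^{m+4}}{16K^3},\qquad t=\Big\lceil\frac1{4c\kappa}\Big\rceil,\qquad c'=c^{63m}\le\frac{\lambda^{2m}}8 .
\]

\medskip\noindent{\bf Revealing coordinates of $Y$.}
Take the set $R$ given by Lemma~\ref{lem:pin} for $\bY\leftarrow\nu$. We have $|R|\le4K^3\lambda^{-m-4}/c\le K^3c^{-153m}$. The detector begins by reading $y_R$. Each outcome $\Omega$ with $\nu(\Omega)>0$ defines a conditional instance
\[
\big(B,\ \mu,\ \nu(\cdot\mid\Omega),\ P\cdot\one[Y\in\Omega]/\nu(\Omega)\big).
\]
The mass and the value on the original instance are the averages of those on the conditional instances.

Call $\Omega$ \emph{good} if its instance has mass at least $c/2$ and the conditional covariance matrix $\Sigma$ of $\by$ satisfies $\|\Sigma\|_F^2\le\kappa N^2$. The first condition holds with probability at least $c/2$. The second fails with probability at most $1/(16t\kappa)\le c/4$. So $\Omega$ is good with probability at least $c/4$. On other outcomes the detector outputs $0$.

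Fix a good outcome. From now on $\nu$ and $P$ refer to its conditional instance. Let $\bar y=\E[\by]$. We ignore sets $S$ with $\mu(S)=0$.

\medskip\noindent{\bf Sampling an element of $S$.}
For $u\in B$ define $w_S(u)=\sum_YP(S,Y,u)/\mu(S)$, and write $w_S(C)=\sum_{u\in C}w_S(u)$. By (A) and (B), and since $P(S,Y,u)=0$ unless $u\in Y$,
\begin{equation}\label{eq:marginals}
w_S(B)\le1,\qquad\sum_S\mu(S)w_S(u)\le\frac{\bar y_u}N\le\frac1N .
\end{equation}
The detector next draws a set $\tilde\bY\leftarrow\nu$ using its own randomness. It orders the elements $v$ with $a_v(\tilde\bY)>0$ by independent exponential clocks of rates $a_v(\tilde\bY)$, and finds the first one that lies in $S$. We call this element the \emph{sample}; if there is none, the detector outputs $0$. For every $S$ and every $v\in B$, condition (A) gives
\begin{equation}\label{eq:sample}
\Pr[\text{the sample is }v]\ge\E\big[q_{\tilde\bY}(v\mid S)\big]\ge w_S(v).
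\end{equation}

What happens next depends on the $B\times B$ matrix
\[
Q=N\sum_S\mu(S)\,w_Sw_S^\top .
\]
It is symmetric, positive semidefinite and nonnegative, and its row sums are at most $1$ by \eqref{eq:marginals}. Let $C_1,\dots,C_r$ be a maximal family of disjoint pockets of $Q$, in the sense of Lemma~\ref{lem:abs}. Let $B_0$ be the rest of $B$.

\medskip\noindent{\bf Case 1: the pockets cover at least $cN/4$ elements.}
For each $i$ and each $u\in C_i$, define
\[
\mu_i(S)=\frac N{|C_i|}\,w_S(C_i)\,\mu(S),\qquad
P_i(S,Y,u)=\frac N{|C_i|}\,w_S(C_i)\,P(S,Y,u).
\]
Then $(C_i,\mu_i,\nu,P_i)$ is an instance. Indeed, $\mu_i$ has total mass at most $1$ by \eqref{eq:marginals}. Condition (A) is inherited, and (B) follows from $w_S(C_i)\le1$. The mass of this instance is
\[
\frac N{|C_i|}\sum_S\mu(S)\,w_S(C_i)^2=\frac{\one_{C_i}^\top Q\one_{C_i}}{|C_i|}\ge c' .
\]
Since $|C_i|\le K^{j-1}$, induction gives a randomized detector $T_i$ for it, of depth at most $K^3(c')^{-\Gamma^{j-1}}$ and value at least $(c')^{\Gamma^{j-1}}$.

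If the sample lies in $C_i$, our detector runs $T_i$ with fresh randomness. If it lies in no pocket, the detector outputs $0$. By \eqref{eq:sample}, the value is at least
\[
\sum_i\sum_{S,Y}\sum_{u\in C_i}P(S,Y,u)\,w_S(C_i)\Pr[T_i(S,Y)=1]
\ \ge\ \sum_i\frac{|C_i|}N\,(c')^{\Gamma^{j-1}}\ \ge\ \frac c4\,(c')^{\Gamma^{j-1}} .
\]

\medskip\noindent{\bf Case 2: the pockets cover fewer than $cN/4$ elements.}
The detector outputs $1$ exactly when the sample lies in $Y$. Let $P(S,Y)=\sum_uP(S,Y,u)\le\mu(S)\nu(Y)$. By \eqref{eq:sample}, the value is at least
\[
\sum_{S,Y}P(S,Y)\sum_{v\in B_0}w_S(v)\,y_v=M+\Delta ,
\]
where $M$ and $\Delta$ are obtained by replacing $y_v$ with $\bar y_v$ and with $y_v-\bar y_v$, respectively.

For the main term, $\sum_YP(S,Y)=\mu(S)w_S(B)$ gives
\[
M=\sum_S\sum_{v\in B_0}\mu(S)w_S(v)\cdot w_S(B)\cdot\bar y_v .
\]
Give the pair $(S,v)$ weight $\mu(S)w_S(v)$. The total weight over $v\in B$ is the mass, which is at least $c/2$. By \eqref{eq:marginals}, pairs with $v\notin B_0$ weigh at most $c/4$. Pairs with $w_S(B)<c/16$ weigh at most $c/16$. By \eqref{eq:marginals} again, so do pairs with $\bar y_v<c/16$. Hence
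\[
M\ge\frac c8\Big(\frac c{16}\Big)^2=\frac{c^3}{2^{11}}\ge2c^{15}.
\]

For the error term, let $Q_0$ and $\Sigma_0$ be the principal submatrices of $Q$ and $\Sigma$ on $B_0$. By $P(S,Y)\le\mu(S)\nu(Y)$ and Cauchy--Schwarz,
\[
\Delta^2\le\sum_{S,Y}\mu(S)\nu(Y)\Big(\sum_{v\in B_0}w_S(v)(y_v-\bar y_v)\Big)^2=\frac{\tr(Q_0\Sigma_0)}N .
\]
By maximality of our family, $Q_0$ has no pocket. So by Lemma~\ref{lem:abs} it has $\rho\le4K^3\lambda^{-m-2}$ eigenvalues above $\lambda$. Thus $Q_0\preceq\lambda I+H$, where $H$ is an orthogonal projection of rank $\rho$. Since $\Sigma_0\succeq0$,
\[
\Delta^2\le\frac{\lambda\tr\Sigma_0+\|H\|_F\|\Sigma_0\|_F}N\le\frac\lambda4+\sqrt{\rho\kappa}\le\frac\lambda4+\frac\lambda2 .
\]
So $|\Delta|\le\sqrt\lambda=c^{15}$, and the value is at least $c^{15}$.

\medskip\noindent{\bf Putting the pieces together.}
In both cases the detector outputs $1$ only if $S\cap Y\neq\emptyset$. Averaging over $\Omega$, its value on the original instance is at least
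\[
\frac c4\cdot\min\Big\{\frac c4\,c^{63m\Gamma^{j-1}},\ c^{15}\Big\}\ge c^{\Gamma^j}.
\]
Its depth is at most
\[
K^3c^{-153m}+\lceil\log(K^m+1)\rceil+K^3c^{-63m\Gamma^{j-1}}\le3K^3c^{-153m\Gamma^{j-1}}\le K^3c^{-\Gamma^j}.
\]
Both bounds use $c\le1/2$ and $\Gamma=200m$. This proves Lemma~\ref{lem:search}, and with it Theorems~\ref{thm:thin} and~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:lower}: A $2^{\Omega(\sqrt k)}$-query non-adaptive lower bound}\label{sec:lower}

We may assume that $k$ is large.

\subsection{The $\YES$ and $\NO$ distributions}

Choose a uniformly random $k$-element set $U\subset[2k]$ and a uniformly random function $b:\{\pm1\}^U\to\{\pm1\}$. Let $s(x)=\sum_{i\notin U}x_i$ and $\theta=\sqrt k/100$. Call $x$ \emph{central} if $|s(x)|\le\theta$. By the central limit theorem, less than a $0.01$ fraction of all points are central.

Functions $f\leftarrow\YES$ and $g\leftarrow\NO$ both equal $1$ at central points. At all other points,
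\[
f(x)=b(x_U),\qquad g(x)=b(x_U)\sgn(s(x)).
\]

\begin{lemma}\label{lem:far}
Every $f$ in the support of $\YES$ has $\dist_k(f)\le0.01$. With probability $1-o(1)$, a function $g\leftarrow\NO$ has $\dist_{1.01k}(g)\ge0.4$.
\end{lemma}

\begin{lemma}\label{lem:indist}
For any fixed $q$ queries, the distributions of the answers under $\YES$ and under $\NO$ have total variation distance at most $q^22^{-\theta}$.
\end{lemma}

By Lemma~\ref{lem:far}, a tester distinguishes the two distributions with advantage $1/3-o(1)$. By Lemma~\ref{lem:indist}, a non-adaptive one must then make $\Omega(2^{\theta/2})$ queries. This proves Theorem~\ref{thm:lower}.

\subsection{Proofs of Lemmas~\ref{lem:far} and~\ref{lem:indist}}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
The first claim is immediate. For the second, let $\phi=\sgn(s)$, with $\sgn(0)=0$. Since $\|g-b\phi\|_1\le0.02$ and the two factors depend on disjoint sets of variables, every $J$ satisfies
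\[
\corr(g,J)\le\corr(b,J\cap U)\cdot\corr(\phi,J\setminus U)+0.02 .
\]
There are at most $2^k\cdot2^{2^{0.99k}}$ juntas of size $0.99k$ on $U$. Each has correlation more than $0.1$ with $b$ with probability at most $\exp(-2^k/200)$. So with probability $1-o(1)$, the first factor is at most $0.1$ whenever $|J\cap U|\le0.99k$.

Any other $J$ of size at most $1.01k$ has $|J\setminus U|\le0.02k$. The function $\phi$ is symmetric in its $k$ variables and has mean zero. So at most a $0.02$ fraction of its Fourier weight lies on subsets of $J\setminus U$, and the second factor is at most $\sqrt{0.02}<0.15$. In both cases $\corr(g,J)\le0.2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:indist}]
Call a pair of queries $x,x'$ \emph{bad} if $x_U=x'_U$, $s(x)>\theta$ and $s(x')<-\theta$. A bad pair differs in more than $\theta$ coordinates, all of which avoid $U$. So a fixed pair is bad with probability at most $2^{-\theta}$.

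Fix $U$ for which no pair is bad. For each $z\in\{\pm1\}^U$, all non-central queries with $x_U=z$ have the same value of $\sgn(s(x))$. Under both distributions they therefore receive one common uniform sign, independently for different $z$. Central queries receive the answer $1$. So the two distributions of answers agree.
\end{proof}

\end{document}
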